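# An arithmetic Riemann–Roch theorem for non-compact ball quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define the holomorphic analytic torsion of a complex hyperbolic manifold with cusps, in any dimension $n\ge2$, and prove an exact arithmetic Riemann–Roch theorem for the resulting Quillen metric. All constants are explicit. The theorem applies to non-compact unitary Shimura varieties of signature $(n,1)$ and neat level. The proof closes each cusp by an orbifold divisor of order $m$ and lets $m\to\infty$.

## 1. Introduction

### 1.1 Previous work

The arithmetic Riemann–Roch theorem of Gillet–Soulé [GS] requires smooth metrics. It therefore excludes the invariant metrics on non-compact Shimura varieties.

For curves this problem is solved. After the curvature formula of Takhtajan–Zograf [TZ], Freixas i Montplet proved the theorem for hyperbolic curves with cusps [Fr]. Freixas i Montplet and von Pippich added elliptic points [FP], and Finski proved general anomaly formulas [Fi].

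In higher dimension, Burgos–Kramer–Kühn constructed the required arithmetic characteristic classes [BKK]. Berman–Freixas i Montplet proved an arithmetic Hilbert–Samuel theorem, which gives the leading term for large weight [BF]. Bruinier–Howard computed the arithmetic volumes of unitary Shimura varieties [BH]. Work in progress on Hilbert modular surfaces is mentioned in [FP]. I know of no exact Riemann–Roch formula in the literature for the invariant metric on a non-compact Shimura variety of dimension greater than one. We prove one for ball quotients of every dimension.

### 1.2 Results

Put $dd^c=\frac i{2\pi}\partial\bar\partial$. The metric $\sum|dz_j|^2$ has Kähler form $\omega=\frac i{2\pi}\sum dz_j\wedge d\bar z_j$, volume form $\omega^n/n!$, and Laplacian $\Box=(\bar\partial+\bar\partial^*)^2=-\sum\partial_j\bar\partial_j$.

Let $\bar X$ be a compact complex manifold of dimension $n=d+1\ge2$. Let $D\subset\bar X$ be a divisor which is a disjoint union of abelian varieties, with normal bundle $N$. A Kähler form $\omega$ on $X=\bar X\setminus D$ has **complex hyperbolic cusps** if a neighbourhood of $D$ is identified with a neighbourhood of the zero section of $N$, on which
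$$\omega=-dd^c\log y,\qquad y=-\log\|v\|^2 .$$
Here $\|\cdot\|$ is a metric on $N$ whose Chern form $\xi$ is negative and translation invariant. We give $D$ the flat Kähler form $-\xi$.

Let $E$ be a line bundle on $\bar X$ with a metric over $X$. It has **weight** $s$ if near $D$ it has a holomorphic frame $e$ with $|e|^2=y^s$. We metrize $E|_D$ by $|e|=1$.

The main example is $X=\Gamma\backslash\mathbb B^n$, for a torsion-free lattice $\Gamma$ whose parabolic elements are unipotent, with its toroidal compactification [AMRT, Mok]. The bundle $K_{\bar X}(D)^{-k}$ has weight $-(n+1)k$. The theorems below cover all $k\ge0$, and in particular the trivial bundle.

Write $\mathsf q$ for the degree operator on $E$-valued $(0,\bullet)$-forms.

**Theorem 1.** *Let $s<1$. Then $\ker\Box^q\cong H^q(\bar X,E)$, and the nonzero spectrum of $\Box$ is bounded away from $0$. For a unique function $\Theta_0(t)$, the limit*
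$$\Theta(t)=\lim_{Y\to\infty}\Big(\int_{X\setminus\{y>Y\}}\operatorname{tr}_s\big(\mathsf q\,e^{-t\Box}(p,p)\big)\frac{\omega^n}{n!}-\Theta_0(t)\log Y\Big)$$
*exists. The function $\zeta_X(\nu)=\Gamma(\nu)^{-1}\int_0^\infty t^{\nu-1}(\Theta(t)-\Theta(\infty))\,dt$ continues meromorphically past $\operatorname{Re}\nu=0$ and is regular at $0$.*

Define the analytic torsion $T(X,E)=-\zeta_X'(0)$. On $\lambda(E)=\bigotimes_q(\det H^q(\bar X,E))^{(-1)^q}$ define the Quillen metric $\|\cdot\|_Q^2=e^{T(X,E)}\|\cdot\|_{L^2}^2$.

Now let $K$ be a number field and $\mathcal S=\operatorname{Spec}\mathcal O_K[1/M]$, with $M\ge1$. Let $f:\mathcal X\to\mathcal S$ be flat and projective, with $\mathcal X$ regular. Let $\mathcal D$ be a divisor, smooth over $\mathcal S$, along which $f$ is smooth, and let $\mathcal E$ be a line bundle. Assume that every complex fibre carries metrics as above, compatibly with complex conjugation.

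Put $T_{\log}=T_{\mathcal X/\mathcal S}(-\log\mathcal D)$, understood as a virtual bundle where $f$ is not smooth. Its metric and that of $\mathcal E$ are log-singular, so they have characteristic classes in the sense of [BKK]. Put $H_j=\sum_{i=1}^j1/i$ and
$$B(u)=\frac{\operatorname{Td}(u)-1}{u},\qquad R(u)=\sum_{j\text{ odd}}\big(2\zeta'(-j)+H_j\zeta(-j)\big)\frac{u^j}{j!}=\sum_jR_ju^j .$$
Let $a(c)$ be the class of the trivial line with $-\log\|1\|^2=c$, where $c$ is evaluated on each complex fibre.

**Theorem 2.** *If $s<1$, then in $\widehat{\mathrm{CH}}{}^1(\mathcal S)_{\mathbb Q}$*
$$\begin{aligned}\hat c_1(\lambda(\mathcal E),\|\cdot\|_Q)={}&f_*\big(\widehat{\operatorname{ch}}(\bar{\mathcal E})\,\widehat{\operatorname{Td}}(\bar T_{\log})\big)^{(1)}+(f|_{\mathcal D})_*\big(\widehat{\operatorname{ch}}(\bar{\mathcal E}|_{\mathcal D})\,\widehat{\operatorname{Td}}(\bar T_{\mathcal D})\,B(\hat c_1(\bar N))\big)^{(1)}\\&+a\Big(\mathcal C-\int_{\bar X}\operatorname{ch}(E)\operatorname{Td}(T_{\log})R(T_{\log})\Big),\end{aligned}$$
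*where*
$$\mathcal C=\frac12\Big(s-\frac{n+1}2\Big)\int_DR(\xi)+\frac12T(D)+\#\pi_0(D)\cdot\kappa,$$
$$\kappa=\sum_{q=0}^{d}(-1)^q\binom dq\Big(q+\frac12\Big)\log(n-q-s).$$
*Here $T(D)$ is the analytic torsion of $(D,\mathcal O_D)$, which vanishes for $n\ge3$.*

The term on $\mathcal D$ is the higher-dimensional form of the Wolpert class $\psi_W$ of [FP]. For a Picard modular surface with $E=\mathcal O$ and boundary curves $D_j=\mathbb C/(\mathbb Z+\tau_j\mathbb Z)$, Kronecker's limit formula gives
$$\mathcal C=-\tfrac34\big(2\zeta'(-1)-\tfrac1{12}\big)D^2-\tfrac12\sum_j\log\big(2\pi|D_j^2|\operatorname{Im}\tau_j\,|\eta(\tau_j)|^4\big).$$

Comparing a cusp with truncated metrics is the strategy of [FP]. Degenerations to cusps are used for Ray–Singer torsion in [ARS, MR]. Our fillings are orbifold versions of the cusp closings of Hummel–Schroeder [HS]. Their advantage is that their local geometry does not depend on $m$.

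### 1.3 Results used

Fix a generator of $\lambda(E)$, and let $\ell$ be minus the logarithm of its squared Quillen norm. Besides [GS] and the formalism of [BKK], we use the following two results.

**(F1) Anomaly formula** ([BGS1]; [Ma1, Theorem 0.1]). Along a path of Hermitian metrics on a compact complex orbifold, $\pm\dot\ell$ is the constant term as $t\to0$ of $\operatorname{Tr}_s(Qe^{-t\Box})$. Here $Q$ is the logarithmic derivative of the pointwise $L^2$ density. In particular $\dot\ell$ is local.

For Kähler metrics, the change in $\ell$ is the integral of the Bott–Chern class of $\operatorname{ch}(E)\operatorname{Td}(T)$, plus the integrals of its equivariant versions over the twisted sectors, divided by their multiplicities. The sign is such that $dd^c$ of this class is the new form minus the old.

**(F2) Immersion formula** ([BL, Bi], with the Bott–Chern current of a divisor from [BGS2]). For $|\zeta|=1$ put $L(\zeta,\nu)=\sum_{k\ge1}\zeta^kk^{-\nu}$ and
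$$\tilde R(\zeta,u)=\sum_{j\ge0}\big(\partial_\nu L(\zeta,-j)+\tfrac12H_jL(\zeta,-j)\big)\frac{u^j}{j!},\qquad R(\zeta,u)=\tilde R(\zeta,u)-\tilde R(\bar\zeta,-u).$$
Let $\gamma$ be an isometric automorphism of finite order of a compact Kähler manifold $M$ and a Hermitian line bundle $E$. Suppose it fixes a smooth divisor $H$ pointwise, acting by $\zeta$ on the normal bundle $N_H$ and by $\epsilon$ on $E|_H$. Suppose $TM|_H=TH\oplus N_H$ holomorphically and orthogonally. Give $\mathcal O(H)$ an invariant metric inducing that of $N_H$, and put $\varphi=-\log\|1_H\|^2$. If $\gamma\neq1$, assume $\varphi=0$ near the other fixed components. Then
$$\begin{aligned}\ell_\gamma(M,E)-\ell_\gamma(M,E(-H))={}&\epsilon\Big(\ell(H,E)-\int_H\operatorname{ch}(E)\operatorname{Td}(TH)R(\zeta,c_1(N_H))\Big)\\&+\delta_{\gamma,1}\int_M\varphi\operatorname{ch}(E)\operatorname{Td}(TM)\operatorname{Td}^{-1}(\mathcal O(H)).\end{aligned}$$
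Here $\ell_\gamma$ is the sum of the $\ell$'s of the eigenspaces of $\gamma$, weighted by the eigenvalues, and generators are chosen compatibly.

## 2. Fillings and excision

Let $A$ be a complex torus of dimension $d\ge0$, with linear coordinates $z_i$, and put $\omega_i=\frac i{2\pi}dz_i\wedge d\bar z_i$. Let $N,F$ be Hermitian line bundles on $A$ with constant Chern forms $\xi=\sum\xi_i\omega_i$ and $\alpha=\sum\alpha_i\omega_i$. On the total space of $\pi:N\to A$, let $D$ be the zero section and $y=-\log\|v\|^2$. Then $dd^cy=\xi$ off $D$, and integration over circles turns $dy\wedge d^cy$ into $dy$.

A **model metric** $g$ is a pair
$$\sum x_i(y)|dz_i|^2+\rho(y)|\partial y|^2\ \text{ on the tangent bundle},\qquad h(y)\|\cdot\|_F^2\ \text{ on }E=\pi^*F .$$
It is Kähler if and only if $x_i'=\xi_i\rho$ for all $i$.

It is a **filling of order $m$** if, for large $y$, we have $\rho=m^{-2}e^{-y/m}$, $h$ is constant, and the $x_i$ are smooth positive functions of $e^{-y/m}$ up to $0$. It is then a smooth orbifold metric in the coordinate $v^{1/m}$. The cohomology of $E$ on this orbifold does not depend on $m$.

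It is **standard** if it is Kähler, $F$ is trivial, all $\xi_i=-1$, and all $x_i$ equal one function $x$. The cusp $g_\infty$ is the standard metric $(x,\rho,h)=(y^{-1},y^{-2},y^s)$.

Fix $y_0$ such that $\{y\ge y_0\}$ lies in the cusp neighbourhood. Fillings of $X$ will agree with $g_\infty$ outside $\{y>y_0+3\}$. A sequence of standard fillings $g_Y$, $Y\to\infty$, is **tame** if $g_Y=g_\infty$ for $y\le Y$ and, uniformly for $y\ge Y$,
$$\rho\le Cy^{-2},\qquad x\asymp Y^{-1},\qquad h\asymp Y^s.$$
Tame sequences of any fixed order exist: interpolate $\rho$ and $h$ on $[Y,Y+1]$.

In the next two lemmas we allow $d=0$, and orbifold points away from $D$. Always $s<1$.

**Lemma 3.** *For $g_\infty$ and for the members of a tame sequence, $\ker\Box^q\cong H^q(\bar X,E)$, and the nonzero spectra have a common positive lower bound. The $L^2$ metrics on cohomology converge to that of $g_\infty$.*

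*Proof.* We use the maximal domain of $\bar\partial$ on $X$. For $g_\infty$ this is the usual domain by completeness. For a filling it is the usual domain because the $\bar\partial$-equation for $L^2$ forms extends across divisors.

On $U=\{y>y_0\}$, write forms as $\sum_k(a_k(y)+\bar\partial y\wedge b_k(y))v^k$, with $a_k,b_k\in\Omega^{0,\bullet}(A,N^{-k})$. Then $\bar\partial=\bar\partial_A+\bar\partial y\wedge\partial_y$. In degree $q$ along $A$, the squared norms of the two components are
$$\int\|a_k\|^2e^{-ky}W\rho\,dy,\qquad\int\|b_k\|^2e^{-ky}W\,dy,\qquad W=hx^{d-q}\asymp\min(y,Y)^{s-d+q}.$$

We solve $\bar\partial$ on $U$ with uniform bounds. The nonzero spectrum of $\Box_A$ on $N^{-k}$ is bounded below independently of $k$, and $x$ is bounded. So $\bar\partial_A^*\Box_A^{-1}$ is a uniformly bounded contracting homotopy on $(\ker\Box_A)^\perp$.

On $\ker\Box_A$, use the primitive $\int_{y_0}^yb_k$ if $k\ge0$, and $-\int_y^\infty b_k$ if $k<0$. These operators are dominated by the cases $k=0$ and $k=-1$. By Muckenhoupt's criterion for the weighted Hardy inequality, they are uniformly bounded because
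$$\int_r^\infty\frac{W}{y^2}\,dy\int_{y_0}^r\frac{dy}W\le C,\qquad\int_{y_0}^r\frac{e^yW}{y^2}\,dy\int_r^\infty\frac{dy}{e^yW}\le C .$$
The first inequality uses $s-d+q<1$.

What remains of a closed form is $\sum a_kv^k$, with $a_k$ harmonic and independent of $y$. Square integrability forces $k\ge0$. In positive degree, ampleness of $N^{-1}$ then forces $k=0$, so the remainder is a constant form on $A$.

Call a form *special* if on $\{y>y_0+2\}$ it is a constant form, or in degree $0$ a holomorphic section extending over $D$. On special forms all our norms are uniformly equivalent, and the mass on $\{y>r\}$ tends to $0$ uniformly as $r\to\infty$.

Cut off the primitives just constructed. Every closed form $\sigma$ of positive degree becomes $\sigma_1+\bar\partial\tau$, with $\sigma_1$ constant on $\{y>y_0+1\}$ and $\|\sigma_1\|+\|\tau\|\le C\|\sigma\|$. If $\sigma_1$ is exact, its constant is zero, as one sees by averaging over a level set of $y$. Any primitive of $\sigma_1$ is then closed on $\{y>y_0+1\}$, so it can be made special in the same way, with a uniform bound.

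Thus the cohomology is independent of the metric. Moreover, the closed range estimate for one smooth filling transfers uniformly to all the metrics. This proves the first two assertions.

Finally, for special closed $\sigma$, the harmonic projection has squared norm $\langle e^{-t\Box}\sigma,\sigma\rangle+O(e^{-ct})$. For fixed $t$ the first term converges as $Y\to\infty$, by finite propagation speed and the uniform tail bound. ∎

**Lemma 4 (excision).** *Let $(X,E)$ and $(X',E')$ have isomorphic cusps. Then $\Theta_X-\Theta_{X'}$ exists without regularization. It has an ordinary heat expansion as $t\to0$ and converges exponentially as $t\to\infty$. The resulting number $\ell(X,g)-\ell(X',g)$ is the same for $g_\infty$ and for every standard filling of every order.*

*Proof.* By locality in (F1), the number is the same for all fillings of one order. So it suffices to prove convergence along a tame sequence.

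Choose fixed cutoffs $\psi,\tilde\psi$ supported in $U$ and equal to $1$ near $D$, with $\tilde\psi=1$ near $\operatorname{supp}\psi$. Then $V=[\Box,\tilde\psi]$ is supported in a fixed compact set disjoint from $\operatorname{supp}\psi$. Duhamel's formula gives
$$\psi e^{-t\Box}\psi-\psi e^{-t\Box'}\psi=-\int_0^t\psi e^{-(t-r)\Box}\,Ve^{-r\Box'}\psi\,dr .$$
Insert a compactly supported cutoff before $V$. By interior elliptic estimates, the integrand is a product of two uniformly Hilbert–Schmidt operators.

By finite propagation speed, the trace norm of the integral is $O(t^\infty)$ as $t\to0$, uniformly in $Y$. For the same reason its trace in each degree converges as $Y\to\infty$. The harmonic projections satisfy $PVP'=0$, so Lemma 3 gives uniform exponential convergence as $t\to\infty$.

The remaining traces carry the factor $1-\psi^2$, of fixed compact support. They converge in the same way, with small-time expansions independent of $Y$. Hence the differences of torsions converge. The $L^2$ metrics converge by Lemma 3. ∎

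## 3. Changing the order of a filling

Attach to a model metric the weights and the power series
$$(\phi_0,\dots,\phi_n)=(-\log h,-\log x_1,\dots,-\log x_d,-\log\rho),\qquad P(u)=e^{u_0}\prod_{j=1}^n\operatorname{Td}(u_j).$$
Let $\beta_g$ be the canonical Bott–Chern form of $0\to T_{\rm vert}\to T\to\pi^*TA\to0$, so that
$$dd^c\beta_g=\operatorname{Td}(T)-\prod_{j\ge1}\operatorname{Td}(dd^c\phi_j).$$
It is a universal expression in the curvature and the second fundamental form. For a filling its restriction to $D$ is zero, since the sequence splits there.

For a filling of order $m$, put $\phi_j^\infty=\lim\phi_j$ for $j<n$, and $\phi_n^\infty=\lim(\phi_n-y/m)=2\log m$. Define
$$S_g=-\frac1{\xi^2}\ {\rm f.p.}\!\int_{y_0}^\infty P(\xi\phi')\,dy+\frac{\phi_0^\infty+\frac12\sum_{j\ge1}\phi_j^\infty}{1-e^{-\xi}},$$
$$\mathcal L(g)=\int_Ae^\alpha S_g+\int_{y\ge y_0}\operatorname{ch}(E)\beta_g .$$
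Here f.p. means that the term linear in the upper limit is removed. We regard $S_g$ as a Laurent series in $\xi$. Its polar part depends only on $y_0$ and $\phi(y_0)$, and we discard it.

For $g_\infty$ we omit the term in $\phi^\infty$. Only the coefficient of $\xi^d$ matters, and its integrand is $O(y^{-n-1})$.

For fillings of fixed order, $\mathcal L$ is a primitive of the anomaly. Indeed, $dd^c\phi_j=\phi_j'\xi+\phi_j''\,dy\wedge d^cy$. So, apart from the variation of $\int\operatorname{ch}(E)\beta_g$, the untwisted term of (F1) is
$$\int_Ae^\alpha\xi^{-1}\int\sum_j\dot\phi_j\,\big(\partial_jP(\xi\phi')\big)'dy.\tag{1}$$
Integration by parts gives the variation of the first term of $S_g$, plus the boundary term
$$\frac{\dot\phi_0^\infty+\frac12\sum_{j\ge1}\dot\phi_j^\infty}{m(1-e^{-\xi/m})}.$$
The twisted sectors add the same expression with denominators $m(1-\zeta^{-1}e^{-\xi/m})$, for $\zeta^m=1$ and $\zeta\ne1$. The total is the variation of $S_g$.

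Put
$$r_m(\xi)=\frac1m\sum_{\zeta^m=1}\frac{R(\zeta,\xi/m)}{1-\zeta^{-1}e^{-\xi/m}} .$$

**Proposition 5.** *The number $\ell(X,g)-\mathcal L(g)+\int_Dr_m(\xi)$ is independent of the standard filling $g$ and of its order $m$.*

For global branched covers, comparisons of this kind are due to Ma [Ma2]. We need a statement at a single divisor, where a global cover need not exist.

*Proof.* Fix $m$. For arbitrary data $(A,N,F)$, let $Z=\mathbb P(N\oplus\mathcal O)$, with divisor at infinity $D_\infty$. Let $E=\pi^*F\otimes\mathcal O(pD_\infty)$, $p\in\mathbb Z$. Fill $D_\infty$ with some order $m'$.

Take two Kähler model metrics which agree for $y\le y_0$ and have orders $m$ and $1$ at $D$. Write $\Delta$ for the difference between the two cases. By the preceding computation,
$$\varepsilon=\Delta(\ell-\mathcal L)$$
does not depend on the choice of metrics. By Lemma 4, it suffices to show that $\varepsilon=\int_Ae^\alpha(r_1-r_m)$.

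*Step 1. There is a smooth symmetric function $J_d$ of the pairs $(\xi_i,\alpha_i)$, defined near $0$ and independent of the torus, such that $\varepsilon=J_d\cdot\int_A\prod\omega_i$.*

Fix $\rho$ and $h$, and put $x_i=1+\tau\xi_i\int_{-\infty}^y\rho$ for $0\le\tau\le1$. This is a path of Hermitian metrics, Kähler at $\tau=1$. By (F1), $\partial_\tau\ell$ is local. The local geometry is defined for all small real $(\xi_i,\alpha_i)$ and depends smoothly on them. So $\partial_\tau\ell$ has the asserted form, and so does $\mathcal L$.

At $\tau=0$, the Dolbeault complex is the orthogonal sum over $k$ of the tensor products of $\Omega^{0,\bullet}(A,F\otimes N^{-k})$ with the $k$-th Fourier mode of the complex of the fibre $\Sigma$. Hence
$$\Theta=\sum_k\Theta_{\Sigma,k}\int_Ae^{\alpha-k\xi}+\sum_k\chi_k(\Sigma)\,\Theta_{A,F\otimes N^{-k}},$$
where $\chi_k(\Sigma)$ is the index in mode $k$. The second sum is finite and independent of the order. The first sum and the change in the $L^2$ metric contribute fixed linear combinations of the numbers $\int_Ae^\alpha\xi^j$. This proves Step 1.

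*Step 2. We have $\varepsilon=\int_Ae^\alpha\mathfrak f(\xi)$ for a power series $\mathfrak f$ depending only on $m$.*

Rescaling $z_i$ multiplies $(\xi_i,\alpha_i)$ by some $a_i>0$ and divides $\int_A\prod\omega_j$ by $a_i$. It does not change $\varepsilon$. So for small $a_i>0$,
$$J_d\big((a_i\xi_i,a_i\alpha_i)_i\big)\int_A\prod\omega_i=\varepsilon\prod a_i .$$
Apply $\partial_{a_1}\cdots\partial_{a_d}$ at $0$. This shows that $\varepsilon$ is given by the multilinear part of the Taylor series of $J_d$. By symmetry,
$$\varepsilon=\sum_j\mathfrak f_{d,j}\int_A\frac{\alpha^{d-j}}{(d-j)!}\,\xi^j .$$

Multiply $A$ by an elliptic curve on which $N$ is trivial and $F$ has degree one. By the product formula for Quillen metrics, $\varepsilon$ is unchanged. The numbers $\int_A\alpha^{d-j}\xi^j$ are linearly independent as functions of the data, already on products of elliptic curves. Hence $\mathfrak f_{d+1,j}=\mathfrak f_{d,j}$, and these numbers define $\mathfrak f$.

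Each coefficient $\mathfrak f_{d,d}$ can be computed from standard data. By Lemma 4 it is independent of $m'$ and $p$.

*Step 3. Computation of $\mathfrak f$.*

Suppose $N=\tilde N^m$. Then $Z$, with order $m$ at both ends, is the quotient of $\tilde Z=\mathbb P(\tilde N\oplus\mathcal O)$ by $\mu_m$. Let $\tilde D$ be the zero section of $\tilde Z$. Metrize $\mathcal O(D)$ by a function $\varphi(y)=-\log\|1_D\|^2$ which equals $y$ for $y\ge y_0$ and $0$ for $y\le-y_0$.

Apply (F2) on $\tilde Z$ to $E(-j\tilde D)$ for $0\le j<m$. Sum over $j$ and average over $\mu_m$. This gives
$$\begin{aligned}\ell(Z,E)-\ell(Z,E(-D))={}&\ell(A,E|_D)+\log m\int_Ae^\alpha-\int_Ae^\alpha(1-e^{-\xi})r_m\\&+\int_Z\varphi\operatorname{ch}(E)\operatorname{Td}(T)\operatorname{Td}^{-1}(\mathcal O(D)).\end{aligned}\tag{2}$$
The term $\log m$ appears because squared norms on the orbifold are $1/m$ times those on $\tilde Z$.

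Subtract the same identity for order $1$ at both ends, using metrics that agree on $|y|\le y_0$. By Step 2 applied at $D_\infty$, changing the order there has the same effect on $E$ and on $E(-D)$. So the left side becomes
$$\int_Ae^\alpha(1-e^{-\xi})(\mathfrak f+\Delta S_g)+\int_{y\ge y_0}(1-e^{-\xi})\,\Delta(\operatorname{ch}(E)\beta_g).\tag{3}$$

On the right, the first two terms of (2) give $\Delta(\phi_0^\infty+\frac12\sum_{j\ge1}\phi_j^\infty)\int_Ae^\alpha$, by (F1) on $A$. In the last term of (2), write $\operatorname{Td}(T)=\prod\operatorname{Td}(dd^c\phi_j)+dd^c\beta_g$. Then use
$$\Delta\int_{y_0}^\infty y\,\big(P(\xi\phi')\big)'dy=-\Delta\ {\rm f.p.}\!\int_{y_0}^\infty P(\xi\phi')\,dy,$$
the Poincaré–Lelong formula for $y$, and $\beta_g|_D=0$. The right side becomes (3) with $\mathfrak f$ replaced by $r_1-r_m$. As the dimension is arbitrary, $\mathfrak f=r_1-r_m$. ∎

## 4. Letting the order tend to infinity

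In this section $d\ge1$, $A=\mathbb C^d/\Lambda$, and the data are standard. Put $\chi=\int_A(-\xi)^d/d!$.

Fix a standard profile $(x_*,\rho_*,h_*)$ in a variable $\eta>0$. Take it equal to $(\eta^{-1},\eta^{-2},\eta^s)$ for $\eta\le\frac12$, and to $(1+e^{-\eta},e^{-\eta},1)$ for $\eta\ge1$. Then
$$g_m:\quad(x,\rho,h)=\big(m^{-1}x_*(y/m),\ m^{-2}\rho_*(y/m),\ m^sh_*(y/m)\big)$$
is a tame sequence of fillings of order $m$. Extend these metrics and $g_\infty$ to $(Z,\mathcal O)$ by one standard metric on $y\le y_0$ that is smooth along $D_\infty$.

Write $a_m\equiv b_m$ if $a_m-b_m$ is a linear combination of $m$, $m\log m$ and $\log m$, plus $o(1)$. Congruent constants are equal.

**Proposition 6.** *Theorem 1 holds for $(Z,g_\infty)$, and*
$$\ell(Z,g_\infty)-\ell(Z,g_m)\equiv\kappa+\frac12T(A)+\Big(\frac s2-\frac d4\Big)\int_AR(\xi).$$

The three terms are computed in §§4.2, 4.4 and 4.5.

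### 4.1 A summation formula

Let $\gamma_0$ be Euler's constant, and put
$$G_j(\theta)=(-i\theta)^{-j-1}\big(2\gamma_0-H_j+2\log|\theta|\big).$$
Differentiate Hurwitz's formula $L(e^{i\theta},\nu)=\Gamma(1-\nu)\sum_l(-i\theta-2\pi il)^{\nu-1}$. This gives the following expression (compare [BG]):
$$R(e^{i\theta},u)=\sum_{j\ge0}u^j\sum_{\theta+2\pi l\ne0}G_j(\theta+2\pi l),$$
with symmetric summation for $j=0$. In particular $R_d=\sum_{l\ne0}G_d(2\pi l)$.

Consequently, suppose that for $0<|\theta|\le\pi$
$$\Phi(\theta)=\theta^{-n-1}(c_1+c_2\log|\theta|)+c\,G_d(\theta)+O\big(|\theta|^{1-n}(1+|\log|\theta||)\big).\tag{4}$$
Since $n\ge2$, it follows that
$$m^{-n}\sum_{0<|l|\le m/2}\Phi(2\pi l/m)\equiv cR_d.\tag{5}$$

The coefficient of $u^d$ in $R(e^{i\theta},u)/(1-e^{-i\theta-u})$ satisfies (4) with $c=\frac12$. Indeed, $(1-e^{-a})^{-1}=a^{-1}+\frac12+O(a)$, and the terms $l\neq0$ of $R$ form a regular series vanishing at $\theta=u=0$. Thus
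$$\int_Ar_m(\xi)\equiv\frac12\int_AR(\xi).\tag{6}$$

### 4.2 Invariant forms

Let $\Pi$ be the orthogonal projection onto forms of Fourier mode $k=0$ with constant coefficients along $A$. It commutes with $\Box$, and its image contains all harmonic forms on $Z$.

For each $0\le q\le d$, the image contains $\binom dq$ copies of the complex
$$\partial_y:L^2(W\rho\,dy)\to L^2(W\,dy),\qquad W=hx^{d-q},$$
placed in degrees $q$ and $q+1$, and it is the sum of these. Let $\Box_0,\Box_1$ be the two Laplacians, with zeta functions $\zeta_0,\zeta_1$. The contribution of one copy to $\ell$ is
$$(-1)^q\Big(\log\frac{\det\Box_1}{\|1\|^2}+q\big(\zeta_0'(0)-\zeta_1'(0)\big)\Big).\tag{7}$$

Use the variable $r$ with $dr=\sqrt\rho\,dy$, and the unitary map $b\mapsto W^{1/2}\rho^{-1/4}b$. Then $\Box_1$ becomes a Schrödinger operator. At a filled end its potential is $\frac34\operatorname{dist}^{-2}$ plus a smooth function. On the cusp, $r=\log y$ and the potential is $\mu^2$, where $\mu=(n-q-s)/2>0$.

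We have $\det(\Box_1+\lambda)=C\cdot\operatorname{Wr}(f_-,f_+)$, with $C$ depending only on the types of the two ends. Here $f_\pm$ solve $(\Box_1+\lambda)f=0$, with the following normalizations:

- at a filled end, $f\sim\operatorname{dist}^{3/2}$;
- on the cusp, $f=k^{-1/2}e^{-kr}$, where $k=\sqrt{\mu^2+\lambda}$.

For two filled ends this is the main theorem of [Le]. With a cusp, integrating the Green function $f_-f_+/\operatorname{Wr}$ up to $r$ gives $\partial_\lambda\log\operatorname{Wr}+r/2k+o(1)$. So both sides have the same logarithmic derivative in $\lambda$. As $\lambda\to\infty$, $\log\det$ has no constant term, and the constant term of $\log\operatorname{Wr}$ is universal by Bessel asymptotics.

At $\lambda=0$, the solutions $Wb=\int_{-\infty}^yW\rho$ and $Wb=\int_y^\infty W\rho$ have Wronskian $\|1\|^2$. To normalize the second for $g_m$, we multiply it by an absolute constant times a power of $m$. For $g_\infty$ it corresponds to $e^{-\mu r}/2\mu$, so we multiply it by $2\mu^{1/2}$.

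For $g_m$ we have $\zeta_0=\zeta_1$. For $g_\infty$, the $t$-derivative of the difference of the two heat densities is a total derivative in $r$. Its boundary value at the cusp is $\mu e^{-t\mu^2}/\sqrt{4\pi t}$. So the difference of the regularized traces is $1-\frac12\operatorname{erfc}(\mu\sqrt t)$. Hence
$$\zeta_0(\nu)-\zeta_1(\nu)=-\frac{\Gamma(\nu+\frac12)\,\mu^{-2\nu}}{2\sqrt\pi\,\Gamma(\nu+1)},\qquad\zeta_0'(0)-\zeta_1'(0)=\log2\mu .$$

Therefore (7) for $g_\infty$, minus (7) for $g_m$, is congruent to $(-1)^q\big((q+\frac12)\log2\mu+C'\big)$, with $C'$ absolute. Since $d\ge1$, the constant $C'$ cancels in the sum over $q$. The total is $\kappa$.

### 4.3 Reduction of the other forms to orbital integrals

Put $\eta=-\log|\tilde v|^2-|z|^2$. Let $\mathbb M=\{(z,\tilde v)\in\mathbb C^d\times\mathbb C:\eta>0\}$, including $\tilde v=0$, with the profile $(x_*,\rho_*,h_*)$. Let $\mathbb B$ be the universal cover of $\mathbb M\setminus\{\tilde v=0\}$, with the cusp profile. This is complex hyperbolic space. Both spaces are complete, with bounded geometry.

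The Heisenberg group acts on both by the isometries
$$\gamma_{\lambda,\theta}(z,\tilde v)=\big(z+\lambda,\ e^{i\theta-\bar\lambda\cdot z-|\lambda|^2/2}\,\tilde v\big).$$
The region $\{y>0\}\subset N$ with the metric $g_m$ is a quotient of $\mathbb M$, and with the metric $g_\infty$ it is a quotient of $\mathbb B$. In both cases $y=m\eta$. The deck group has translations $m^{-1/2}\Lambda$ and central angles $\frac{2\pi}m\mathbb Z$.

For $m\le\infty$ and $Y\ge y_0$, we have on $Z$ and on these quotients
$$\big\|1_{\{y\ge Y\}}(1-\Pi)(1+\Box)^{-n-1}\big\|_{HS}^2\le C/\min(Y,m).\tag{8}$$
To see this, consider a slab $\{Y\le y\le2Y\}$ with $Y\le m$, or the slab $\{y\ge m\}$. Elliptic estimates on the cover bound the $C^1$ norm of a form $\sigma$ on the slab by $C\operatorname{vol}(\text{slab})^{-1/2}\|(1+\Box)^{n+1}\sigma\|$. The projection $\Pi$ averages over Heisenberg elements that move a frame by $O(\min(Y,m)^{-1/2})$. So $(1-\Pi)\sigma$ gains this factor. Integrating over the slab and summing dyadically gives (8).

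Let $\Theta_m^\perp$ be the part of $\Theta$ coming from $1-\Pi$. By (8) and finite propagation speed, $\Theta^\perp_m(t)\to\Theta_\infty^\perp(t)$ for each $t$. By (8) and Lemma 3, these functions decay exponentially, uniformly in $m$. So it remains to study $\mathcal M[\Theta^\perp_\infty-\Theta_m^\perp]$, where
$$\mathcal M[f]=\partial_\nu\big|_{\nu=0}\ \Gamma(\nu)^{-1}\int_0^1t^{\nu-1}f(t)\,dt .$$

Let $\psi(\eta)$ be $0$ for $\eta\le\frac18$ and $1$ for $\eta\ge\frac14$. Discard the difference of the traces weighted by $1-\psi$. In the traces weighted by $\psi$, replace $Z$ by the quotient of $\mathbb M$ or $\mathbb B$. By (8) and finite propagation speed, the total error is $O(t)$ uniformly in $m$. It also tends to $0$ for each $t$. So it contributes $o(1)$ to $\mathcal M$.

For the rest of this section, $x,\rho,h$ denote the profile of $\mathbb M$ or $\mathbb B$ as functions of $\eta$. Let $K_t$ be the heat kernel there. Put $k_t(\gamma,\eta)=\operatorname{tr}_s(\mathsf q\,\gamma K_t(\gamma^{-1}o,o))$, where $o$ is a point with $z=0$ and height $\eta$.

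Unfolding shows that the heat density with respect to $d\eta$ is
$$\chi m^{-n}\sum_\theta x^d\rho\,k_t(\gamma_{0,\theta},\eta)+\chi m^{-d}\sum_{\lambda\in m^{-1/2}\Lambda\setminus0}e(t,\lambda,\eta),\tag{9}$$
$$e(t,\lambda,\eta)=x^d\rho\int k_t(\gamma_{\lambda,\theta},\eta)\,\frac{d\theta}{2\pi}.$$
Angles are taken modulo $2\pi$ on $\mathbb M$, and in $\mathbb R$ on $\mathbb B$. The integral over $\theta$ appears because, for $\lambda\ne0$, conjugation by a translation shifts $\theta$ by a nonzero linear form in that translation.

The density of the $\Pi$-part is the integral of $e$ over $\lambda\in\mathbb C^d$, of which the second sum in (9) is a Riemann sum. The identity element contributes $O(m^{-n})$ to $\mathcal M$.

### 4.4 Non-central elements

We apply $\mathcal M$ to the second sum in (9) minus the corresponding integral. Let $\delta$ be the distance from $o$ to $\gamma o$. For small $\delta$,
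$$k_t=t^{-n}e^{-\delta^2/t}(a_0+O(t)),$$
with $a_0$ smooth. By symmetry $a_0$ is even in $\lambda$, and $\delta$ is even in $\theta$. So we may replace $a_0$ by its even part in $\theta$.

Consider $\mathbb M$, and put $u=e^{-\eta}$. At $\lambda=\theta=0$ we have $a_0=\operatorname{tr}_s\mathsf q=0$. At $\lambda=u=0$, the element $\gamma$ rotates one coordinate. There $a_0=\epsilon(\cos\theta-1)$, where $\epsilon=1$ if $d=1$ and $\epsilon=0$ otherwise. Hence
$$a_0=\epsilon(\cos\theta-1)+O(\delta^2),\qquad\delta^2\asymp|\lambda|^2+u\theta^2 .$$
Near $\lambda=u=0$ we have $\delta^2=(|\lambda|^2+2u(1-\cos\theta))(1+O(u+|\lambda|^2))$, and the measure $x^d\rho\,d\eta$ is $(1+O(u))\,du$. Also
$$\int_0^\infty(\cos\theta-1)e^{-2u(1-\cos\theta)/t}\,\frac{du}t=-\frac12,\qquad\int_{-\pi}^\pi\!\int_0^1e^{-cu\theta^2/t}\,du\,d\theta=O(t^{1/2}).$$
For large $\lambda$ we use the Gaussian bound on $K_t$ and $\delta\ge c\log|\lambda|$. Altogether, for $t\le1$,
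$$\int\psi\,e\,d\eta=-\frac\epsilon2\,t^{-d}e^{-|\lambda|^2/t}+O\big(t^{1/2-d}(1+|\lambda|^2/t)^{-n}\big).\tag{10}$$

The Riemann sums of the remainder, with the origin omitted, are $O(t^{1/2})$ uniformly in $m$. They converge to its integral for each $t$. So the remainder contributes $o(1)$.

By Poisson summation, the main term gives $-\frac\epsilon2\big(\operatorname{Tr}e^{-mt\Box_A}-1-\chi(mt)^{-d}\big)$, with $\Box_A$ acting on functions. Applying $\mathcal M$ gives a quantity congruent to $-\frac12T(A)$.

On $\mathbb B$, homogeneity shows that the density with respect to $dy/y$ is $\chi y^{-d}\sum_{\lambda\in y^{-1/2}\Lambda\setminus0}e(t,\lambda,1)$. The same argument bounds $e(t,\lambda,1)$ by the remainder in (10). So this sum minus its integral is $O(t^{1/2})$. By derivative bounds on $K_t$, it is also $O(t^{-C}y^{-1/2})$. Hence it is $O(t^{1/4}y^{-c})$ for some $c>0$. The region $y\ge m/8$ therefore contributes $o(1)$.

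Thus the non-central elements contribute $\frac12T(A)$ to Proposition 6.

### 4.5 Central elements

For $\theta\ne0$ put $\Phi(\theta)=\mathcal M\big[\int\psi\,x^d\rho\,k_t(\gamma_{0,\theta},\eta)\,d\eta\big]$. We claim that $\Phi_{\mathbb M}-\Phi_{\mathbb B}$ satisfies (4) with $c=d!\,(\frac s2-\frac d4)$.

Both functions are bounded for $\theta$ in a compact set away from the identity, by the usual heat expansions. For small $\theta$, write
$$k_t=t^{-n}e^{-\delta^2/t}\sum_{j=0}^nt^ja_j+O(t).$$
The remainder contributes $O(1)$. Up to a further $O(1)$, we may replace
$$\int_0^1t^{\nu-1+j-n}e^{-\delta^2/t}\,dt\quad\text{by}\quad\Gamma(n-j-\nu)\,\delta^{2(\nu+j-n)}.$$
Indeed, their difference is entire in $\delta^2$ and has at most a simple pole at $\nu=0$.

We have $\delta^2=\rho\theta^2(1+O(\theta^2))$. The last factor and the $a_j$ are smooth in $(\theta,e^{-\eta})$ on $\mathbb M$, and in $\theta/\eta$ on $\mathbb B$. So the $\eta$-integrals continue meromorphically in $\nu$. They have at most a simple pole at $0$, and none when $j=n$. A Taylor term $t^j\theta^i$ of $\sum t^ja_j$ contributes at order $\theta^{i+2j-2n}$, possibly with a logarithm. Give $\theta$ degree $1$ and $t$ degree $2$. We need only the terms of degree at most $n$.

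We find them by Getzler's filtration argument [BGV, Chapter 4]. Let $\mathcal F_k$ be the span of products of at most $k$ degree-preserving derivations of $\Lambda^\bullet\bar T^*$. The supertrace vanishes on $\mathcal F_{n-1}$, and $\mathsf q\in\mathcal F_1$. The Lichnerowicz formula reads $\Box=\frac14\nabla^*\nabla+\mathcal B+\text{scalar}$. Here $\mathcal B\in\mathcal F_1$ is induced by the curvature of $E\otimes K^{-1/2}$. That curvature has eigenvalues $p/x$, repeated $d$ times, and $-p'/\rho$, where
$$p=\big(\log h+\tfrac12\log(x^d\rho)\big)' .$$

In a radially parallel frame, the connection form lies in $\mathcal F_1$ and vanishes at the origin. By induction, the transport equations place the order-$i$ Taylor coefficient of the $j$-th heat coefficient in $\mathcal F_{j+\lfloor i/2\rfloor}$. The zeroth heat coefficient is a scalar $1+O(\delta^2)$. The first is $-\mathcal B$ plus a scalar at the origin.

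Put $w=\pm i\theta$; the sign is immaterial, since we sum over $\pm\theta$. Relative to parallel transport and up to $O(\theta^3)$, the element $\gamma$ acts on $E$ by $e^{w(\log h)'}$. It acts on $\bar T^*$ with eigenvalues $e^{w(\log x)'}$ and $e^{w(\log\rho)'}$. The order-$i$ Taylor coefficient of its action on forms lies in $\mathcal F_i$.

It follows that there are no terms of degree less than $n-1$. Those of degrees $n-1$ and $n$ agree with those of
$$e^{w(\log h)'}\,\partial_\tau\big|_{\tau=0}\Big[(1-e^{\tau-U/x})^d(1-e^{\tau+U'/\rho})\Big],\qquad U=w\rho+tp .$$
Here we used $x'=-\rho$. After multiplication by $x^d\rho$, in degrees at most $n$ this equals
$$(xU^d)'(1+wp)-\tfrac n2U^dU' .$$

The part of degree $n-1$ gives the first term of (4). The part of degree $n$, multiplied by $t^{-n}e^{-\rho\theta^2/t}$, is
$$-t^{-n}w^n\rho^ne^{-\rho\theta^2/t}\,\Psi'+\big(d\cdot t^{-d}w^{d-1}x\rho^{d-1}p\,e^{-\rho\theta^2/t}\big)',$$
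$$\Psi=\log h+\tfrac d2\log x+\tfrac{n+1}2\log\rho .$$
For large $\operatorname{Re}\nu$, the total derivative leaves no boundary term at $\eta=\infty$. Its contribution is supported on $\operatorname{supp}\psi'$, and so is the same for $\mathbb M$ and $\mathbb B$. The other term gives
$$-\frac{\Gamma(n-\nu)}{\Gamma(\nu)}\,|\theta|^{2\nu}(-w)^{-n}\int\psi\,\rho^\nu\,\Psi'\,d\eta .$$

In both geometries, $\Psi-\sigma\log\rho$ tends to $0$ exponentially as $\eta\to\infty$, where
$$\sigma_{\mathbb M}=\frac{n+1}2,\qquad\sigma_{\mathbb B}=\frac{n+1}2+\frac d4-\frac s2 .$$
Integration by parts gives $\int\psi\rho^\nu\Psi'\,d\eta=-\sigma/\nu-\int\psi'\Psi\,d\eta+O(\nu)$. The middle term is the same in both geometries. So the degree $n$ part of $\Phi_{\mathbb M}-\Phi_{\mathbb B}$ is
$$(\sigma_{\mathbb M}-\sigma_{\mathbb B})(-w)^{-n}\,\partial_\nu\big|_{\nu=0}\frac{\Gamma(n-\nu)|\theta|^{2\nu}}{\Gamma(1+\nu)}=d!\Big(\frac s2-\frac d4\Big)G_d(\pm\theta).$$
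This proves the claim.

On $\mathbb B$ there remain the angles $|\theta|>\pi$. Since $k_t$ depends only on $\theta/\eta$, we substitute $\eta\mapsto|\theta|\eta$. This shows that the continued Mellin transform is $O(|\theta|^{-n})$, locally uniformly away from its poles. So the sum over $\theta$ can be continued termwise, and these angles contribute $O(m^{1-n})$.

Finally $\chi\,d!\,R_d=-\int_AR(\xi)$, because $R_d=0$ for even $d$. By (5), the central elements contribute $(\frac s2-\frac d4)\int_AR(\xi)$ to $\ell(Z,g_\infty)-\ell(Z,g_m)$.

For one fixed $m$, the same decomposition shows that $\Theta$ exists for $(Z,g_\infty)$. It also shows that its zeta function continues to $\operatorname{Re}\nu>-\frac14$ and is regular at $0$. Together with Lemma 3, this proves Proposition 6. ∎

## 5. Proof of the theorems

Let $X'$ be the disjoint union of the models $Z\setminus D$, one for each cusp of $X$. Theorem 1 follows from Lemmas 3 and 4 and Proposition 6.

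### 5.1 Comparison with a smooth metric

By scaling, the region $y\ge m/2$ contributes $O(m^{-n})$ to the integrals defining $\mathcal L(g_m)$ and $\mathcal L(g_\infty)$. Each $\phi_j^\infty$ of $g_m$ is a multiple of $\log m$. Thus $\mathcal L(g_m)\equiv\mathcal L(g_\infty)$.

Let $g$ be a standard filling of order $1$. Proposition 5 and (6) give
$$\ell(X,g_m)\equiv\ell(\bar X,g)-\mathcal L(g)+\mathcal L(g_\infty)+\int_Dr_1-\frac12\int_DR(\xi).$$
By Lemma 4, $\ell(X,g_\infty)-\ell(X,g_m)$ is the sum over the cusps of the expression in Proposition 6. Adding the two formulas gives a congruence between constants, which is therefore an equality:
$$\boxed{\ \ell(X,g_\infty)=\ell(\bar X,g)+\mathcal L(g_\infty)-\mathcal L(g)+\int_D\frac{R(\xi)}{1-e^{-\xi}}+\mathcal C.\ }\tag{11}$$
This comparison of Quillen metrics needs no arithmetic model.

### 5.2 The arithmetic formula

Write $I(T,g)=f_*\big(\widehat{\operatorname{ch}}(\mathcal E)\widehat{\operatorname{Td}}(T)\big)^{(1)}$, computed with the metrics $g$, and define $I(T_{\log},\cdot)$ likewise. The theorem of Gillet–Soulé [GS, Theorem 7] states that
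$$\hat c_1(\lambda(\mathcal E),\|\cdot\|_{Q,g})=I(T,g)-a\Big(\int_{\bar X}\operatorname{ch}(E)\operatorname{Td}(T)R(T)\Big).$$

In $K$-theory, $T=T_{\log}+\mathcal O(D)-\mathcal O$. The restrictions of $E$ and $T_{\log}$ to $D$ have trivial Chern classes. Hence
$$\int_{\bar X}\operatorname{ch}(E)\operatorname{Td}(T)R(T)=\int_{\bar X}\operatorname{ch}(E)\operatorname{Td}(T_{\log})R(T_{\log})+\int_D\frac{R(\xi)}{1-e^{-\xi}} .$$
Let $I_{\mathcal D}$ be the boundary term in Theorem 2. In view of (11), it remains to prove
$$I(T,g)-a(\mathcal L(g))=I(T_{\log},g_\infty)-a(\mathcal L(g_\infty))+I_{\mathcal D}.\tag{12}$$

Choose weights $\phi^\circ$ equal to those of the cusp near $y_0$ and equal to $0$ for $y\ge Y$. They define smooth metrics $g^\circ$ on $E$ and $T_{\log}$. Define $\beta^\circ$ and $\mathcal L(g^\circ)$ as before, with $\phi^\infty=0$.

Metrize $\mathcal O(D)$ by a function $\varphi(y)=-\log\|1_D\|^2$ which equals $0$ for $y\le Y+1$ and $y$ for large $y$. Adding $\varphi$ to $\phi_n^\circ$ gives a Hermitian filling $g'$ of order $1$. We pass from $g$ to $g_\infty$ in three steps.

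*From $g$ to $g'$.* Computation (1) concerns Bott–Chern classes only, so it does not require the Kähler condition. It gives
$$I(T,g)-a(\mathcal L(g))=I(T,g')-a(\mathcal L(g')).$$

*From $g'$ to $g^\circ$.* The complexes $[T_{\log}\to T]$ and $[\mathcal O\to\mathcal O(\mathcal D)]$ both resolve $N$. Where $\varphi=0$, both maps are isometries. On $y\ge Y$, the second complex embeds isometrically in the first as its vertical part, and the quotient is the identity map of $\pi^*TD$. Additivity of Bott–Chern classes gives
$$\widehat{\operatorname{Td}}(T,g')=\widehat{\operatorname{Td}}(T_{\log},g^\circ)\,\widehat{\operatorname{Td}}(\mathcal O(\mathcal D))+a\big(\beta_{g'}-\beta^\circ\operatorname{Td}(\mathcal O(D))\big).$$

Write $\widehat{\operatorname{Td}}(\mathcal O(\mathcal D))=1+\hat c_1B(\hat c_1)$, and intersect with the divisor of the section $1_{\mathcal D}$. On $\mathcal D$ the vertical line in $T_{\log}$ is isometrically trivial, so
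$$\widehat{\operatorname{Td}}(T_{\log},g^\circ)|_{\mathcal D}=\widehat{\operatorname{Td}}(\bar T_{\mathcal D})+a(\beta^\circ|_D).$$
Put $c=c_1(\mathcal O(D))$. We find that $I(T,g')-I(T_{\log},g^\circ)-I_{\mathcal D}$ is $a$ of
$$\int_D\beta^\circ B(c)+\int\varphi\,(1+dd^c\beta^\circ)B(c)+\int\big(\beta_{g'}-\beta^\circ-\beta^\circ cB(c)\big).$$
By the Poincaré–Lelong formula, this equals $\int\varphi B(c)+\int(\beta_{g'}-\beta^\circ)$. Integration by parts gives
$$\int\varphi B(c)=-\int_D\xi^{-2}\ {\rm f.p.}\!\int_{y_0}^\infty\big(\operatorname{Td}(\xi\varphi')-1\big)\,dy .$$
So the total is $\mathcal L(g')-\mathcal L(g^\circ)$.

*From $g^\circ$ to $g_\infty$.* By the definition in [BKK], $I(T_{\log},\cdot)$ changes by the integral of the log-log Bott–Chern class. Log-log forms have no residues, so computation (1) applies again. Its boundary term is $O(y^{-n}\log y)$ and vanishes at infinity. The change is therefore $a(\mathcal L(g_\infty)-\mathcal L(g^\circ))$.

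Adding the three steps proves (12), and hence Theorem 2. ∎
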